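\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\vp}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\pb}{\bar\partial}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\newcommand{\fp}{\mathop{\rm f.p.}}
\newcommand{\ev}[1]{\langle #1\rangle}
\newcommand{\qed}{\hfill\rule{1ex}{1ex}\medskip}
\newcommand{\pf}{\noindent\emph{Proof}: }
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}

\begin{document}

\title{Convergence of Conformal Perturbation Theory\\ for Gepner Models with Flow Equations}
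\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that conformal perturbation theory has a positive radius of convergence at the Gepner models $(1)^6$ and $(1)^9$, in all of their 80, respectively 168, supersymmetric marginal directions. The first model is a K3 theory, the second a Calabi-Yau theory of central charge 9. The summed correlation functions satisfy the $N=(2,2)$ superconformal Ward identities. For real couplings they are reflection positive, and almost all of the theories obtained have irrational scaling dimensions. The proof uses a renormalization group flow around the conformal theory, in which the symmetries are broken by the cutoff and restored in the limit.
\end{abstract}

\section{Introduction}

A two-dimensional conformal field theory is deformed by inserting $\exp\int O$ into its correlation functions, where $O$ is a marginal field. Expanding and renormalizing gives the series of conformal perturbation theory. It is a long-standing conjecture that this series converges when $O$ is exactly marginal, see [DGS]. Its most important instance concerns $N=(2,2)$ theories. The moduli spaces of K3 and Calabi-Yau theories are believed to contain the solvable models of Gepner [G], and convergence would establish that theories exist in a neighbourhood of these points.

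Convergence is known for solvable deformations, such as the change of radius of a free boson [DGS]. Moriwaki [M1] constructed the current-current deformations of general full vertex algebras, and the Thirring model has been constructed by renormalization group methods [BFM]. Rigorous $N=(2,2)$ theories are available for tori and at special points such as a particular K3 surface [M2]. For the other directions there are arguments for exact marginality in perturbation theory [D], [NS], a first order analysis of the symmetries [FGK], and low order computations, e.g.\ [Ke]. Kriz [Kr] studied the deformations order by order in an algebraic framework and stressed that convergence was missing from the existing arguments.\footnote{He also reports obstructions, in his framework, for the quintic. That model is not treated here.} To our knowledge no open subset of the moduli space of K3 theories has been constructed.

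We prove convergence for the Gepner models $(1)^6$ and $(1)^9$ in all supersymmetric marginal directions. The precise result is Theorem 1 in Section 2. Exact marginality is part of the conclusion. The theorem concerns the Neveu-Schwarz sector on the plane and on square tori. It covers any number of fields of dimension below an arbitrary bound, and the radius we obtain depends on this bound. We do not prove the conjecture for arbitrary conformal theories, and we do not treat modular invariance or sewing in higher genus.

The strategy is the one by which Kopper and M\"uller [KM] restore the Slavnov-Taylor identities of Yang-Mills theory with the flow equations of Polchinski [P]. One first controls the flow for a general interaction, with a cutoff that disregards the symmetry. The violation of the symmetry is then written as an operator insertion, which obeys a linear flow equation. It disappears with the cutoff once its finitely many relevant parts are made to vanish. Three further steps are needed here.

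First, there is no Gaussian measure to decompose. We write the interaction as a gas of clusters of local fields and replace the fluctuation integral by the operator product expansion. One step of this flow is an analytic map of a Banach space, which is the reason for convergence. Second, the deformation breaks most of the currents of the Gepner model. They make up the relevant part of the violating insertion, and we cancel this part by including a charge rotation in each step. Third, we do not solve the remaining conditions one by one. We move along an analytic vector field for which the derivative of the violations vanishes to the same order as the violations themselves.

Several ingredients are borrowed. The hard core form of conformal perturbation theory is described in [C], and the separate treatment of small and large clusters comes from [BY]. The basic bound is a version of Onsager's inequality [O]. That a conformal theory may be a fixed point only up to a flavour rotation was observed in [JO], [FGS]. Connections on the space of fields were studied in [RSZ]. The first order computation with the currents follows [D], [FGK], and the passage from first order to all orders is modelled on the $T^1$ lifting argument of deformation theory [R].

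Section 2 describes the models and states the theorem. In Section 3 we set up the flow and construct correlation functions at its fixed points. Section 4 derives the violated Ward identity and the formula for a first order variation. In Section 5 the superconformal identities are restored, and in Section 6 reflection positivity. Appendix A lists the states of low dimension, and Appendix B proves the bounds on the undeformed theory.

\section{The undeformed theory}

Let $r=6$ or $r=9$, and consider the lattice of vectors $\al=(\al_L,\al_R)$
\begin{equation}
\Gamma=\Big\{\frac{(m,\bar m)}{\sqrt3}\ :\ m,\bar m\in\mathbb Z^r,\ \ m-\bar m\in3\mathbb Z^r+\mathbb Z(1,\dots,1),\ \ \sum_i m_i\in3\mathbb Z\Big\}.
\end{equation}
The form $\al_L\cdot\beta_L-\al_R\cdot\beta_R$ is integral on $\Gamma$. Let $V$ be the state space of the corresponding lattice theory. It is generated from the vertex operators $V_\al$ by the modes of $r$ holomorphic and $r$ antiholomorphic currents $j^\nu$ of unit normalization. This is the Neveu-Schwarz sector of the model $(1)^r$. The free boson stress tensor $T$ and the fields
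\[
J=3^{-1/2}\sum_{\nu\le r}j^\nu,\qquad G^\pm=(2/3)^{1/2}\sum_{\nu\le r}V_{\pm\sqrt3\,{\bf e}_\nu}
\]
generate the $N=2$ algebra with central charge $r$. In our convention
\[
\{G^+_n,G^-_{n'}\}=2L_{n+n'}+(n-n')J_{n+n'}+\tfrac r3(n^2-\tfrac14)\de_{n+n',0}\,.
\]
We write $W$ for any of $T,J,G^\pm$, $h_W$ for its weight and $W_n$ for its modes. Every statement about them has an antiholomorphic counterpart, which we do not repeat.

The normalized oscillator monomials $e$ form an orthonormal basis of $V$. Each has weights $(h,\bar h)$, a dimension $\De_e=h+\bar h\in\frac16\mathbb N_0$, a spin $h-\bar h$, a charge $\al\in\Gamma$, and R-charges $q=\frac13\sum m_i$, $\bar q=\frac13\sum\bar m_i$. Let $V_\De$ be the subspace of dimension $\De$; $V_0$ is spanned by the vacuum $\one$, and $\sum_e2^{-\De_e}<\infty$. States of half-integer spin are odd. The signs from reordering odd fields are left implicit.

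On the torus $\mathbb C/(S\mathbb Z+iS\mathbb Z)$ the correlation functions $\ev{\cdots}^0_S$ are given by the normalized trace, with ${\rm Im}\,x$ as Euclidean time. They are covariant under a common rescaling of $S$ and the points, and they vanish unless the total charge is zero. Hermitian conjugation defines an antilinear involution $\theta$ of $V$. It preserves the weights, reverses the charges and permutes the basis up to phases. On products of fields $\theta$ also replaces $x$ by $\bar x$ and reverses the order. If $F$ is supported in $0<{\rm Im}\,x<S/2$, then
\begin{equation}\label{rp0}
\ev{\theta F\cdot F}^0_S\ge0,
\end{equation}
since this is the trace of an operator times its adjoint.

Let $\cM\subset V_2$ be the complex span of the states
\begin{equation}\label{marg}
G^{-q}_{-1/2}\,\bar G^{-\bar q}_{-1/2}\,\Phi ,
\end{equation}
where $\Phi$ has weights $(\frac12,\frac12)$ and R-charges $q,\bar q\in\{\pm1\}$. Every $t\in\cM$ is uniquely a sum of four such terms, with states $\Phi_t^{q,\bar q}$. We call $t$ real if $\theta t=t$. The following facts are checked in Appendix A.

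\begin{lemma}
The space $\cM$ has dimension $80$ for $r=6$ and $168$ for $r=9$. There are no states of weights $(\frac12,0)$ or $(0,\frac12)$. The states of weights $(1,0)$ or $(0,1)$ with $q=\bar q=0$ are spanned by the $j^\nu$. If a nonzero $\Phi$ with R-charges $(q,\bar q)$ exists, there is no state of weights $(1,\frac12)$ and R-charges $(2q,\bar q)$, nor of weights $(\frac12,1)$ and R-charges $(q,2\bar q)$.
\end{lemma}

A \emph{configuration} $\om$ is a finite family of \emph{sites} $(x_i,\rho_i,e_i)$ such that $\rho_i\le\frac14$ and the discs $D(x_i,\rho_i)$ are disjoint. It stands for the product $\prod e_i(x_i)$, and the $x_i$ are its \emph{centres}. Let $Q(\om)$ be its total charge. Let $\mu_\om$ be the $\mathbb R^{2r}$-valued measure which spreads the charge of $e_i$ uniformly over the circle $\pa D(x_i,\rho_i)$. We define
\begin{equation}\label{w}
w(\om)=e^{-\cE(\om)}\prod_iB\Big(\frac B{\rho_i}\Big)^{\De_{e_i}},\qquad
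\cE(\om)=c_0\int_0^{1/4}\frac{dR}{R^3}\int d^2y\,\big|\mu_\om(D(y,R))\big|^2 .
\end{equation}
The weight $w$ is multiplicative over configurations whose centres are more than $1$ apart. In Appendix B we prove

\begin{lemma}
For suitable $B\ge1$ and $c_0>0$ one has $|\ev\om^0_S|\le B\,w(\om)$ for all $S\ge10$. If the discs of $\om$ lie in $D(0,\de)$, $\de\le\frac14$, the coefficients of the operator product expansion $\om=\sum_e\om_e\,e(0)$ satisfy
\begin{equation}\label{ope0}
|\om_e|\le(B\sqrt\de\,)^{\De_e}\,w(\om).
\end{equation}
The expansion holds in every correlation function whose other centres lie outside $D(0,1)$.
\end{lemma}

We fix $\la\ge8$ so large that $4B^2\sqrt{2/\la}\le\frac12$. Throughout, $a=\la^{-M}$ with $M\in\mathbb N_0$. Suppose that a function of $a$ is, up to $o(1)$ as $a\to0$, a finite linear combination of terms $a^pM^l$. Its \emph{finite part} $\fp$ is then the coefficient of $a^0M^0$. We also fix a smooth real radial function $\chi$, equal to $1$ for $|y|\le\frac14$ and to $0$ for $|y|\ge\frac12$, and put $\chi_a(y)=\chi(y/a)$.

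\begin{theorem}
Let $\De_*\ge2$ and $V_*=\bigoplus_{\De\le\De_*}V_\De$. There is $t_*>0$ such that for $t\in\cM$, $\|t\|<t_*$, there exist operators $W_n(t)$ and correlation functions
\[
\ev X^t_S,\qquad X=\vp_1(x_1)\cdots\vp_m(x_m),\quad\vp_j\in V_*,\quad m\ge0,
\]
on every square torus and on the plane $(S=\infty)$. They are multilinear, graded symmetric, translation invariant and continuous at distinct points. The following statements hold, each identity being asserted when all states in it belong to $V_*$.
\begin{enumerate}
\item[i)] They are holomorphic in $t$ and reduce to those of the Gepner model at $t=0$. The radius $t_*$ does not depend on $m$, on the points or on $S$.
\item[ii)] The $W_n(t)$, $\bar W_n(t)$ satisfy the $N=(2,2)$ algebra with central charge $r$. The field $\one$ is the unit, $L_{-1}(t)$ acts as $\pa$, and
\begin{equation}\label{ward}
\ev{W(z)X}^t_\infty=\sum_j\sum_{n>-h_W}\frac{\ev{\cdots(W_n(t)\vp_j)(x_j)\cdots}^t_\infty}{(z-x_j)^{n+h_W}}\,.
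\end{equation}
This function is $O(z^{-2h_W})$ at infinity, so that the correlation functions are globally superconformally invariant.
\item[iii)] Let $O_s=\sum_{q,\bar q}G^{-q}_{-1/2}(st)\,\bar G^{-\bar q}_{-1/2}(st)\,\Phi^{q,\bar q}_t$. For $S<\infty$, order by order in $s$,
\begin{equation}\label{cpt}
\frac d{ds}\ev X^{st}_S=\fp\int d^2y\,\Big(1-\sum_j\chi_a(y-x_j)\Big)\ev{O_s(y)X}^{st}_S\,.
\end{equation}
\item[iv)] For real $t$ the correlation functions are reflection positive.
\item[v)] For real $t$ the trace of $L_0(t)+\bar L_0(t)$ on the span of $j^1,\dots,j^r$ is $r+2\pi^2\|t\|^2+O(\|t\|^3)$. Hence for almost every real $t$ some scaling dimension is irrational.
\end{enumerate}
\end{theorem}

Equation (\ref{cpt}), with $O_0=t$, is the recursion which defines renormalized conformal perturbation theory. By i) its solution converges.

\section{Renormalization without Ward identities}

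\subsection{The flow equation for the interaction}

A \emph{polymer} is a nonempty configuration with radii $\rho_i\le\rho_0:=1/(4\la)$, whose centres are connected by steps of length less than $2$, together with a point at distance at most $2$ from some centre. This point is its \emph{root}. Let $\ell(\om)$ be the minimal length of a connected set containing the root and the centres. Two polymers are \emph{compatible} if their sets of centres are at distance at least $2$.

An \emph{interaction} $U$ is a complex measure on polymers, on a torus or on the plane. For bookkeeping each polymer also carries an integer \emph{rank}. We put
\[
\|U\|_\kappa=\sup_y\int|U|(d\om)\,w(\om)\,e^{\kappa\ell(\om)}\,1({\rm root}\in D(y,1)),\qquad\|U\|=\|U\|_8 .
\]
On a torus the partition function of an even interaction is
\begin{equation}\label{Z}
Z(U)=\sum_{n\ge0}\frac1{n!}\int U(d\om_1)\cdots U(d\om_n)\ 1_{\rm comp}\ \ev{\om_1\cup\dots\cup\om_n}^0_S\,,
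\end{equation}
where $1_{\rm comp}$ imposes pairwise compatibility. It does not depend on roots or ranks. By Lemma 2 it converges absolutely, and $|Z(U)-1|\le B(e^{CS^2\|U\|}-1)$. Here and below $c,C$ are positive constants independent of the cutoff.

We use a flow in discrete steps. The image $\om'$ of a polymer $\om$ is formed in two stages. If $\ell(\om)\le1/\la$, we first \emph{fuse} $\om$: we replace it by its operator product expansion about the root $y$, that is by $\sum_e\om_e\,(y,\frac14,e)$. In all cases we then divide positions and radii by $\la$ and multiply each field $e$ by $\la^{-\De_e}$. For $\si\in\mathbb C^{2r}$ the flow equation is $U\mapsto\cR_\si U$, with
\begin{equation}\label{flow}
\cR_\si U=\sum_{n\ge1}\frac1{n!}\int U(d\om_1)\cdots U(d\om_n)\ 1_{\rm comp}\,1_{\rm conn}\ e^{i\si\cdot Q}\ [\om_1'\cup\dots\cup\om_n'] .
\end{equation}
Here $1_{\rm comp}$ refers to the $\om_i$, and $1_{\rm conn}$ requires that the incompatibility graph of the images be connected. The bracket is the unit mass on the union, which is a polymer of charge $Q$. It inherits the highest rank of its constituents, and its root is chosen uniformly among the roots of the constituents of that rank. The side of the torus changes from $S$ to $S/\la$.

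\begin{prop}
For $\|U\|$ and $|\si|$ small, uniformly in $S\ge10\la$ and on the plane, $\cR_\si U$ is analytic in $(U,\si)$ and
\begin{equation}\label{bd}
\|\cR_\si U\|_{16}\le C\|U\| .
\end{equation}
On a torus $Z(\cR_\si U)=Z(U)$.
\end{prop}

\pf In a compatible family the root of a polymer to be fused is at distance more than $1$ from the centres of the others, whether these are fused or not. So fusion does not change the correlation function in (\ref{Z}). Neither does rescaling. We group the images into connected components; the product of their factors $e^{i\si\cdot Q}$ is $1$ by charge conservation. Polymers with compatible images are themselves compatible, so $1_{\rm comp}$ factorizes over the components. This gives the last statement.

By (\ref{ope0}) with $\de=2/\la$ and the choice of $\la$, fusion increases the total weight of a polymer by at most a constant factor. Consider the union of the images, of length $\ell$ and charge $Q$. The factors $\la^{-\De_e}$ compensate the change of the radii in (\ref{w}). The part $R\le1/(4\la)$ of $\cE$ is the sum of the energies of the constituents before rescaling. The function $y\mapsto\mu(D(y,R))$ has integral $\pi R^2Q$ and a support of area at most $C(1+\ell)$. Thus the part $\frac18\le R\le\frac14$ of $\cE$ is at least $c|Q|^2/(1+\ell)$, and for small $\si$
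\[
|e^{i\si\cdot Q}|\,e^{-c|Q|^2/(1+\ell)}\le e^{1+\ell}.
\]
Since $\ell\le\sum_i(\ell(\om_i)/\la+2)$, each constituent contributes to the norm $\|\cdot\|_{16}$ a factor of at most $p(\om_i)=Cw(\om_i)e^{3\ell(\om_i)}$.

We bound $1_{\rm conn}$ by a sum over spanning trees, starting from the constituent which provides the root. Write $\om_1\sim\om$ if the images are incompatible. The centres of $\om$ are covered by $C(1+\ell(\om))$ unit discs, and the root of $\om_1$ then lies within $\ell(\om_1)+3\la$ of one of them. Hence, for small $\|U\|$,
\[
\int|U|(d\om_1)\,p(\om_1)\,e^{1+\ell(\om_1)}\,1(\om_1\sim\om)\le C\|U\|(1+\ell(\om))\le1+\ell(\om).
\]
By induction on the height, as in [KP], the sum over all trees attached to $\om$ is at most $e^{1+\ell(\om)}$. This proves (\ref{bd}), and analyticity follows from the uniform absolute convergence. \qed

Let $\cB$ be the Banach space of measures on plane polymers rooted at $0$, with the norm $\|\cdot\|$. We embed $V$ in $\cB$ by identifying $e$ with the unit mass on the site $(0,\rho_0,e)$. For $u\in\cB$ let $u(y)$ be its translate with root $y$. We call $k\in\cB$ \emph{invariant} if it is even, invariant under rotations, and has R-charges zero. We also write $k$ for the interaction $\int k(y)\,d^2y$, of rank $0$. The flow maps it to an interaction of the same form. A \emph{fixed point} is a small pair $(k,\si)$ with $k$ invariant and
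\begin{equation}\label{fix}
\cR_\si k=k .
\end{equation}

\subsection{The flow equation for insertions}

We add to $k$ the terms $\sum_{j\le m}\zeta_ju_j(x_j)$, where $u_j\in\cB$ and the $\zeta_j$ are nilpotent sources of the same parity as $u_j$. Their ranks are larger than $1$ and decrease with $j$. On the plane, the coefficient of $\prod_{j\in I}\zeta_j$ in (\ref{flow}) is an insertion $u_I\in\cB$ at $x_I/\la$, where $x_I=x_{\min I}$. For a single insertion this is the linear flow equation $u\mapsto\cT u$, with $\cT$ analytic in $(k,\si)$. A polymer in $u_I$ has centres near all the points $x_j/\la$, $j\in I$. So (\ref{bd}) and the Cauchy estimates give
\begin{equation}\label{uI}
\|\cT u\|_{16}\le C\|u\|,\qquad\|u_I\|\le C\,e^{-c\,{\rm diam}\{x_j:\,j\in I\}}\prod_{j\in I}\|u_j\| .
\end{equation}

Let $\cT_0$ be $\cT$ at $k=\si=0$. It acts on the closure of $V$ by $e\mapsto\la^{-\De_e}e$. Its $N$-th power maps every polymer with $\ell\le\la^{N-2}$ into this subspace. On the other polymers it has norm at most $\exp(-4\la^{N-2})$. Therefore the nonzero spectrum of $\cT_0$ consists of the isolated eigenvalues $\la^{-\De}$, with spectral subspaces $V_\De$. For small $(k,\si)$ let $P_\De$ be the corresponding Riesz projection of $\cT$ and $\cV_\De$ its range. We call the elements of $\cV_\De$ \emph{fields}. The map $P_\De:V_\De\to\cV_\De$ is an isomorphism which preserves spin and R-charges. Through it a field has nominal weights $(h,\bar h)$. For $\De'\in\frac16\mathbb N_0$,
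\begin{equation}\label{irr}
\Big\|\cT^N\Big(1-\sum_{\De\le\De'}P_\De\Big)\Big\|\le C\la^{-(\De'+1/12)N}.
\end{equation}

We use this in two situations.\footnote{Integrals of $\cB$-valued functions are mixtures of measures. They commute with $\cT$, which is given by a measurable kernel, and with $P_\De$, which is a norm limit of polynomials in $\cT$.} In the \emph{numerical case} $\De,\De'\le\De_*$, and $(k,\si)$ is small depending on $\De_*$. In the \emph{formal case} all coefficients lie in a finite-dimensional commutative local algebra $A$, such as $\mathbb C[s]/(s^n)$, and $k,\si$ vanish modulo its maximal ideal. They are then small for a suitable algebra norm on $A$, so that all bounds apply. In the formal case all $P_\De$ exist, and on $\cV_\De$ the operator $\cT^{\pm M}$ is $a^{\pm\De}$ times a polynomial in $M$.

A polymer is \emph{large} for the torus of side $S$ if its set of centres has diameter at least $S/4$. We transfer plane interactions to the torus after discarding the large polymers. Let $Z_S[\prod u_j(x_j)]$ be the coefficient of $\zeta_1\cdots\zeta_m$ in the resulting partition function.

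\begin{lemma}
There is $S_0$ such that at every sufficiently small fixed point, for $S\ge S_0$, $Z_S[1]=1+O(\|k\|)$ and
\begin{align}
\Big|Z_S\Big[\prod u_j(x_j)\Big]\Big|&\le CS^C\prod\|u_j\|,\label{apri}\\
Z_{\la S}\Big[\prod u_j(x_j)\Big]&=\sum_\pi Z_S\Big[\prod_{I\in\pi}u_I(x_I/\la)\Big]+O\Big(e^{-cS}\prod\|u_j\|\Big).\label{step}
\end{align}
The sum is over the partitions of $\{1,\dots,m\}$. The constants depend on $m$, but the smallness condition does not.
\end{lemma}

\pf A union in (\ref{flow}) which is not large has no large constituent, and it lifts isometrically to the plane. On such polymers the torus flow therefore agrees with the plane flow. By (\ref{bd}) the large part of $\cR_\si U$ has norm at most $Ce^{-cS}\|U\|$, which is less than $\frac12\|U\|$ if $S_0$ is large. So under iteration the source-free interaction remains $k$ plus a large part of norm $O(\|k\|)$. The source terms grow by a bounded factor in each step. After $O(\log S)$ steps the side lies in $[S_0,\la S_0)$, and the bound following (\ref{Z}) gives the first two claims. The error in (\ref{step}) comes from dropping the large part after one step. Switching this part off linearly, we can treat it as one more insertion, of norm $O(S^2e^{-cS})$, and the same iteration applies. \qed

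For a product $X=\prod\vp_j(x_j)$ of fields at distinct points put $X_N=\prod(\cT^{-N}\vp_j)(\la^Nx_j)$. The correlation functions of the fixed point are
\begin{equation}\label{corr}
\ev X_S=\lim_{N\to\infty}Z_{\la^NS}[X_N],\qquad S>0 .
\end{equation}
By (\ref{uI}), (\ref{apri}) and (\ref{step}) consecutive terms differ by $O(e^{-c\la^N})$. Thus the limit exists, uniformly in $(k,\si)$ and locally uniformly in the points, and
\begin{equation}\label{scal}
\Big\langle\prod\vp_j(\la x_j)\Big\rangle_{\la S}=\Big\langle\prod(\cT\vp_j)(x_j)\Big\rangle_S .
\end{equation}

Next let $x_1=0$ and $|x_j|\le\frac12$. Place insertions $u_j$ at $\la^Nx_j$, $N\ge1$, and apply the plane flow $N$ times. Denote the coefficient of $\zeta_1\cdots\zeta_m$ by $\Pi_N(u_1,x_1;\dots;u_m,x_m)\in\cB$. It is a finite composition of the maps in (\ref{uI}). We define it by the same composition, with $k$ in every step, when $(k,\si)$ is not a fixed point. Sorting the terms by the first step in which two insertions are joined gives
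\begin{equation}\label{Pi}
\|\Pi_N\|\le\beta_N:=C\sum_{i=1}^Ne^{-c\la^i}\prod_j\|\cT^{N-i}u_j\| .
\end{equation}
This holds locally uniformly for distinct points, and for $N=1$ without restriction. For fields, the limit $\Pi(\vp_1,x_1;\dots)=\lim_N\Pi_N(\cT^{-N}\vp_1,x_1;\dots)$ exists by the same estimate and is analytic in $(k,\si)$. We put
\[
K^\De_\Psi(y)\vp=P_\De\,\Pi(\vp,0;\Psi,y),\qquad0<|y|\le\tfrac12,
\]
with the sign that corresponds to the order $\Psi(y)\vp(0)$.

\begin{prop}
At a fixed point let $X$ be a product of fields at distinct points different from $0$. Then, locally uniformly in these points,
\begin{align}
Z_{S/a}[u(0)X_M]&=\sum_{\De\le\De'}\ev{(\cT^MP_\De u)(0)\,X}_S+O(a^{\De'+1/12}\|u\|),\label{exp}\\
Z_{\la^NS/a}\Big[\prod u_j(\la^Nx_j)\,X_{M+N}\Big]&=Z_{S/a}[\Pi_N(0)X_M]+O(e^{-c/a}\beta_N).\label{merge}
\end{align}
In the formal case one has the asymptotic expansion, to all orders in $a$,
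\begin{equation}\label{ope}
\ev{\Psi(ay)\vp(0)X}_S\sim\sum_\De\ev{(K^\De_\Psi(ay)\vp)(0)\,X}_S,\qquad
K^\De_\Psi(ay)=\cT^MK^\De_{\cT^{-M}\Psi}(y)\,\cT^{-M}.
\end{equation}
Moreover, in the formal case a field is zero if its two-point functions with all fields vanish almost everywhere on all tori.
\end{prop}

\pf For $u\in\cV_\De$, (\ref{exp}) is the convergence of (\ref{corr}). If $P_\De u=0$ for $\De\le\De'$, we apply (\ref{step}) until the side is of order one. The step at side $\la^iS$ produces an error $O(e^{-c\la^i}\|\cT^{M-i}u\|)$, and (\ref{irr}), (\ref{apri}) give (\ref{exp}).

For (\ref{merge}) we apply (\ref{step}) $N$ times. Large polymers, and terms in which a factor of $X$ is joined to another insertion, cost a factor $e^{-c\la^i/a}$ at side $\la^iS/a$. They give the stated error. After one step every polymer has a centre within $2/\la$ of its root. Two such polymers with roots at distance at most $1$ are incompatible. So at the end only the term survives in which all $u_j$ have been joined. The same observation shows that further steps act on $\Pi_N$ by $\cT$, which is the second formula in (\ref{ope}). The first one follows from (\ref{merge}) with $N\to\infty$ and (\ref{exp}).

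In the undeformed theory the two-point functions on large tori tend to those on the plane, which separate the fields. Thus finitely many smeared two-point functions define a map on $\bigoplus_{\De\le\De'}\cV_\De$ which is injective modulo the maximal ideal of $A$. Its matrix has an invertible maximal minor, so the map is injective. \qed

We shall use the last statement without comment to pass from correlation functions to fields.

\section{Violated Ward identities}

\subsection{The violation as an insertion}

Let $\eps^2=0$ and vary $(k,\si)$ to $(k+\eps\de k,\si+\eps\de\si)$, with $\de k$ invariant. An index $\eps$ marks varied quantities, and $\de k'$ denotes the variation of $\cR_\si k$. If the variation is switched on with a profile $f$ and treated as an insertion, one step of the flow turns $\de k$ into $\la^2\cT\de k$ rather than $\de k'$. The following identity expresses the difference through an insertion $v$ which multiplies $\nabla f$.

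\begin{prop}
There is $v\in\cB^2$, linear in $(\de k,\de\si)$ and analytic in $(k,\si)$, which is a vector under rotations and has R-charges zero, with the following property. Let $f$ be smooth, with $|f|,|\nabla f|\le C$, and constant on the discs $D(x_j,d_j)$. At a fixed point
\begin{multline}\label{vwi}
\int d^2y\,Z_S\Big[\big(f(y)(\la^2\cT\de k-\de k')-\nabla f(y)\cdot v\big)(y)\,\prod u_j(x_j)\Big]\\
=\sum_jZ_S\big[\cdots\big(if(x_j)\,\de\si\cdot Q\,u_j+\tilde u_j\big)(x_j)\cdots\big]+O\Big(S^Ce^{-cd}\prod\|u_j\|_{16}\Big).
\end{multline}
Here $d$ is the minimum of $S$ and the distances between the $x_j$. The insertions $\tilde u_j$ are linear in $u_j$ and in $(\de k,\de\si)$, analytic in $(k,\si)$, and $\|\tilde u_j\|\le Ce^{-cd_j}\|u_j\|_{16}$. At $k=\si=0$,
\begin{equation}\label{v0}
\nabla f\cdot v=\frac i\pi\Big(\pb f\sum_{\nu\le r}\de\si_\nu\,j^\nu+\pa f\sum_{\nu>r}\de\si_\nu\,j^\nu\Big).
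\end{equation}
\end{prop}

\pf We first describe how to move a root. Let $y,y'$ be two possible roots of a polymer. Join them through its centres by a polygon with steps of length at most $2$ and with the least number of steps, averaging over all such polygons. Every second vertex of it belongs to a $2$-separated set, so its length is at most $C(1+\ell)$. Write $f(y)-f(y')$ as the integral of $\nabla f$ along the polygon, and root the polymer at the integration point. This does not affect (\ref{Z}). In this way a translation invariant interaction multiplied by $f(y)-f(y')$ takes the form $\int\nabla f(y)\cdot v(y)\,d^2y$. The norm $\|v\|$ is bounded by the norm $\|\cdot\|_{16}$ of that interaction.

Now $\la^2\cT\de k$ and the variation of $\cR_\si k$ at fixed $\si$ arise from the same terms of (\ref{flow}). In the former the root is that of the constituent $\de k$, in the latter it is chosen among all constituents. Their difference, with profile $f$, is therefore of the form just described. This gives the first part of $v$, which vanishes at $k=0$.

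The rest of $\de k'$ is $i\de\si\cdot Q\,\cR_\si k=i\de\si\cdot Qk$. Consider a compatible family of polymers $\om_i$ with roots $y_i$ and union $\om$. Let $\eta_i$ be a fixed Lipschitz function of the distance from the centres of $\om_i$, equal to $1$ up to distance $\frac12$ and to $0$ from distance $1$ on. For $\nu\le r$ the function $\ev{j^\nu(z)\om}^0$ is elliptic, and its residues in $\om_i$ add up to $Q^\nu(\om_i)\ev\om^0$. So its integral against $\pb\eta_i$ is $-\pi Q^\nu(\om_i)\ev\om^0$, and its integral against $\pb(f(1-\sum\eta_i))$ is zero. It follows that
\begin{equation}\label{noe}
\sum_if(y_i)Q^\nu(\om_i)\ev\om^0+\frac1\pi\int d^2z\Big[\pb f\,\big(1-\sum_i\eta_i\big)-\sum_i\big(f(z)-f(y_i)\big)\pb\eta_i\Big]\ev{j^\nu(z)\om}^0=0 .
\end{equation}
For $\nu>r$ replace $\pb$ by $\pa$. We multiply (\ref{noe}) by $i\de\si_\nu$ and sum over the families in $Z_S[\prod u_j(x_j)]$. The first term gives the insertion of $if\de\si\cdot Qk$ and the terms with $Qu_j$ in (\ref{vwi}).

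The bracket in (\ref{noe}) vanishes within $\frac12$ of any centre. We form one polymer, rooted at $z$, from the site $(z,\rho_0,j^\nu)$ and all $\om_i$ with a centre at distance less than $2$ from $z$. The remaining $\om_i$ then form an arbitrary family compatible with it. If no $u_j$ has been absorbed, moving roots gives the second part of $v$, and (\ref{v0}) is the term in which nothing is absorbed. In this definition we use $\cR_\si k$ for $k$. This changes nothing at a fixed point, and by (\ref{bd}) it makes $v$ analytic everywhere near $0$.

If exactly one $u_j$ has been absorbed, we root the polymer at $x_j$ and obtain $\tilde u_j$. Such a polymer must reach the support of $\nabla f$, so that $\ell\ge d_j-2$, which gives the bound. Terms with two absorbed insertions and large polymers have $\ell\ge cd-C$. By (\ref{apri}) they are contained in the error. \qed

Since $\nabla f$ carries one power of the cutoff, the relevant part of $v$ consists of its components of dimension at most $1$. The components of $v$ have spin $\pm1$, so $P_\De v=0$ for $\De<1$. By Lemma 1, $P_1v$ has $2r$ coordinates. Given an invariant field $O\in\cV_2$, we impose the \emph{renormalization conditions}
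\begin{equation}\label{rc}
P_2\,\de k+(1-P_2)(\de k-\de k')=O,\qquad P_1v=0 .
\end{equation}
At $k=\si=0$ we have $\de k'=\la^2\cT_0\de k$, and $1-\la^2\cT_0$ is invertible on the kernel of $P_2$. Together with (\ref{v0}) this shows that the linear system (\ref{rc}) is invertible there. Hence it has a unique solution $(\de k,\de\si)$, analytic in small $(k,\si)$. From now on $(\de k,\de\si)$ is this solution. By (\ref{irr}),
\begin{equation}\label{virr}
\la^N\|\cT^Nv\|\le C\la^{-N/12}.
\end{equation}

\subsection{The first order variation}

Let $\vp_\eps\in\cV_{\De,\eps}$ be a lift of $\vp\in\cV_\De$. Let $E_N$ denote the term of order $\eps$ generated by the interaction $k+\eps\int\chi(\la^{-N}y)\de k(y)\,d^2y$ together with the insertion $\cT_\eps^{-N}\vp_\eps$ at $0$. Other insertions are far away and are not varied. With $u_1=u$ at $0$ and $u_2=\de k$ at $y$ we have
\[
\cT_\eps u=\cT u+\eps\int d^2y\,u_{\{1,2\}}+i\eps\,\de\si\cdot Q\,\cT u .
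\]
At a fixed point, (\ref{step}) followed by (\ref{vwi}) with $f=\chi(\la^{-N}\cdot)$ therefore turns $E_{N+1}$ into
\begin{equation}\label{rec}
E_N+\int d^2y\ \nabla f(y)\cdot v(y)\,(\cT^{-N}\vp)(0)+\hat u_N(0).
\end{equation}
Here $\hat u_N$ is the sum of $\tilde u$ from Proposition 3 and of $\int(\chi(\la^{-N-1}y)-1)u_{\{1,2\}}\,d^2y$ with $u_1=\cT^{-N-1}\vp$. Thus $\|\hat u_N\|\le Ce^{-c\la^N}\|\vp\|$. Transporting $E_1$ and all the corrections to the unit scale leads us to define
\begin{equation}\label{Y}
\begin{split}
Y(\vp_\eps)={}&\cT\,\pa_\eps(\cT_\eps^{-1}\vp_\eps)+\la^2\int d^2y\,\chi(y)\,\Pi_1(\cT^{-1}\vp,0;\de k,y)\\
&+\sum_{N\ge1}\Big(\int d^2y\,\nabla\chi(y)\cdot\Pi_N(\cT^{-N}\vp,0;\la^Nv,y)+\cT^N\hat u_N\Big).
\end{split}
\end{equation}
By (\ref{Pi}) and (\ref{virr}) the $N$-th term is $O(\la^{-N/12})$. So $Y$ is defined and analytic for all small $(k,\si)$, whether or not (\ref{fix}) holds. Put $D\vp_\eps=P_\De Y(\vp_\eps)$. Since $D(\eps\psi)=\psi$ for $\psi\in\cV_\De$, every field has exactly one lift with $D\vp_\eps=0$. We call it \emph{parallel}. It has the same spin and R-charges as $\vp$. We identify varied and unvaried fields through parallel lifts, and write $\de$ for the variation of correlation functions and operators in this identification.

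\begin{prop}
Let $(k,\si)$ be a fixed point in the formal case, and suppose that $\cT O=\la^{-2}O$. Then $(k+\eps\de k,\si+\eps\de\si)$ is a fixed point, and
\begin{align}
\de\ev X_S&=\fp\int d^2y\,\Big(1-\sum_j\chi_a(y-x_j)\Big)\ev{O(y)X}_S\,,\label{first}\\
\de\cT\,\cT^{-1}&=\int d^2y\,\big(\chi(y)-\chi(\la y)\big)K^\De_O(y)\qquad\mbox{on }\cV_\De\,.\label{dT}
\end{align}
The expansion which defines the finite part is locally uniform in the points.
\end{prop}

\pf Put $u=\la^2\cT\de k-\de k'$. We apply (\ref{vwi}) on the torus of side $S/a$, with the insertions $X_M$ and the profile $f(a\,\cdot)$, where $f$ vanishes near the points of $X$. The right hand side is $O(e^{-c/a})$. By (\ref{exp}) and (\ref{rc}) the term with $v$ is $O(a^{1/12})$, and
\[
a^{-2}\sum_{\De\le2}\int d^2y\,f(y)\,\ev{(\cT^MP_\De u)(y)X}_S=O(a^{1/12}).
\]
The term with index $\De$ is $a^{\De-2}$ times a polynomial in $M$. Hence each term vanishes, and $P_\De u=0$ for $\De\le2$. For $\De=2$ this says $P_2\de k'=\la^2\cT O=O=P_2\de k$. With (\ref{rc}) we get $\de k'=\de k$, which is the first claim. For $\De<2$ it then says $(\la^2\cT-1)P_\De\de k=0$, so that $P_\De\de k=0$.

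To prove (\ref{first}) we take the term of order $\eps$ in (\ref{corr}) at cutoff $\la^{-M-N}$. We split $\de k$ by the partition of unity formed by the $\chi_a(y-x_j)$ and their complement, and let $N\to\infty$ at fixed small $a$. Since $\de k-O$ has no components of dimension at most $2$, the complement gives the integral in (\ref{first}), by (\ref{exp}). The part near $x_j$, together with the variation of the $j$-th insertion, is $E_N$ for the field $\cT_\eps^{-M}\vp_{j,\eps}$. By (\ref{rec}) and (\ref{merge}) it tends to
\begin{equation}\label{disc}
Z_{S/a}\big[Y(\cT_\eps^{-M}\vp_{j,\eps})(x_j/a)\,X'_M\big]+O(e^{-c/a}),
\end{equation}
where $X'$ is the product of the other fields. Indeed, the errors in the $N$-th use of (\ref{rec}) are $O(e^{-c\la^N/a})$, and those in (\ref{merge}) are $O(e^{-c/a}\la^{-N/12})$. By (\ref{exp}) the expression (\ref{disc}) has an expansion in terms $a^pM^l$. For $\vp_j\in\cV_\De$ the coefficient of $a^0$ is the correlation function of $X'$ with the field
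\[
\psi(M)=\cT^MD\,\cT_\eps^{-M}\vp_{j,\eps},
\]
which is polynomial in $M$. The sum of all parts does not depend on $a$. So the integral has such an expansion too, and (\ref{first}) follows from $\psi(0)=0$.

Finally, the parts near $x_j$ for $a$ and for $a/\la$ differ by the integral of $\ev{O(y)X}_S$ against $(\chi_a-\chi_{a/\la})(y-x_j)$. Comparing finite parts with the help of (\ref{ope}), we find that $\psi(0)-\psi(1)$ is the right hand side of (\ref{dT}) applied to $\vp_j$. By definition $\psi(1)=-\de\cT\,\cT^{-1}\vp_j$. \qed

\section{Restoration of the superconformal Ward identities}

\subsection{The identities and the marginal fields}

Suppose that fields $\one,T,J,G^\pm,\bar T,\bar J,\bar G^\pm$ have been chosen, with the nominal weights and R-charges of their namesakes. We define the modes on $\cV_\De$ by
\begin{equation}\label{modes}
W_n\vp=\frac1{2\pi i}\oint_{|z|=1/2}dz\,z^{n+h_W-1}K_W^{\De-n}(z)\vp ,
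\end{equation}
with $K^{\De'}=0$ if $V_{\De'}=0$. They are analytic in $(k,\si)$, linear in $W$, and they shift nominal weights and R-charges in the usual way. At a fixed point in the formal case we consider the following \emph{Ward identities}.
\begin{enumerate}
\item[W1)] The correlation functions are smooth at distinct points, $\ev{\one(x)X}_S=\ev X_S$, and $\ev{W(z)X}_S$ is holomorphic in $z$.
\item[W2)] For two holomorphic currents and $n>-h_W$, the field $W_nW'$ is the same combination of $\one$, the currents and their images under $L_{-1}$ as in the undeformed theory.
\item[W3)] $L_{-1}$ acts as $\pa$ in correlation functions, $J_0$ is the R-charge $q$, $L_0-\bar L_0$ is the spin, and $\cT=\la^{-H}$ with $H=L_0+\bar L_0$.
\end{enumerate}
Assume that they hold, together with their antiholomorphic counterparts. The integral of $z^{n+h_W-1}\ev{W(z)\vp(0)X}_S$ over $|z|=a/2$ does not depend on $a$. It therefore equals its finite part, and (\ref{ope}) shows that the $\ev{(W_n\vp)(0)X}_S$ are the Laurent coefficients. If $W_n\bar W'\neq0$ for some $n>-h_W$, the derivative $\pa_x$ of the leading pole of $\ev{W(z)\bar W'(x)X}_S$ could not cancel, contrary to W1). So these products are regular. By the usual deformation of contours, W2) and W3) now imply that the modes satisfy the $N=(2,2)$ algebra with central charge $r$.

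\begin{lemma}
Assume W1)--W3). Let $O$ be a sum of fields (\ref{marg}), where now $\Phi\in\cV_1$ has nominal weights $(\frac12,\frac12)$ and R-charges $(q,\bar q)$. Then $\cT O=\la^{-2}O$, and the singular part of $W(z)O(y)$ is
\begin{equation}\label{tot}
\pa_y\,\frac{\Psi_W(y)}{z-y},\qquad\Psi_T=O,\quad\Psi_J=0,\quad\Psi_{G^\pm}=G^\pm_{1/2}O .
\end{equation}
\end{lemma}

\pf Take $q=\bar q=1$; the other cases are symmetric. By Lemma 1 there are no fields with the weights and R-charges of $G^\pm_{1/2}\Phi$ or $G^+_{-1/2}\Phi$. So these vanish, as does $W_n\Phi$ for $n\ge1$. From $\{G^+_{-1/2},G^-_{1/2}\}=2L_0-J_0$ we get $L_0\Phi=\frac12\Phi$. The same relations hold for $\Phi'=\bar G^-_{-1/2}\Phi$. For $O=G^-_{-1/2}\Phi'$ the algebra gives
\[
L_0O=O,\qquad G^+_{1/2}O=2\Phi',\qquad G^+_{-1/2}O=2L_{-1}\Phi' .
\]
Apart from $L_{-1}O$, all other $W_nO$ with $n>-h_W$ vanish. This is (\ref{tot}). In the same way $\bar L_0O=O$, and W3) gives $\cT O=\la^{-2}O$. \qed

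\subsection{The inductive step}

\begin{prop}
Assume W1)--W3) over $A$, and let $O$ be as in Lemma 4. Then W1)--W3) hold over $A[\eps]$, for the fixed point of Proposition 4 and the parallel lifts of $\one$ and of the currents.
\end{prop}

\pf For $n>-h_W$ define an operator on $\cV_\De$ by
\begin{equation}\label{dW}
\dot W_n\vp=\int d^2y\ \pa\chi(y)\,y^{n+h_W-1}K^{\De-n}_{\Psi_W}(y)\vp ,
\end{equation}
and similarly $\dot{\bar W}_n$ with $\pb\chi$ and $\bar y$. Since $\Psi_W$ has dimension $h_W$, (\ref{ope}) gives
\begin{equation}\label{dW2}
\ev{(\dot W_n\vp)(0)X}=\fp\int d^2y\ \pa\chi_a(y)\,y^{n+h_W-1}\ev{\Psi_W(y)\vp(0)X}.
\end{equation}

\emph{Translations.} Differentiate the integral in (\ref{first}) with respect to $x_j$ at fixed $a$. The derivative acts either on the field or on $\chi_a(y-x_j)$, and the second term is the integral in (\ref{dW2}) for $W_n=L_{-1}$. Integrate this identity and its antiholomorphic counterpart along a segment and take finite parts. We find that in the varied theory $\pa$ acts as $L_{-1}+\eps\dot L_{-1}$ and $\pb$ as $\bar L_{-1}+\eps\dot{\bar L}_{-1}$. By iteration the varied functions are smooth. The identity for $\one$ follows directly from (\ref{first}).

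\emph{Holomorphy.} By (\ref{tot}), $\ev{O(y)W(0)X}$ equals $-\pa(F(y)/y)$ plus a function smooth at $y=0$, where $F(y)=\ev{\Psi_W(y)X}$ is smooth there. Hence
\[
\int d^2y\ \pb\chi_a\,\ev{O(y)W(0)X}=\int d^2y\ \pa\pb\chi_a\,\frac{F(y)}y+O(a).
\]
The function $\pa\pb\chi_a$ is radial and has integral zero. It annihilates the Taylor terms $1/y$, $1$ and $\bar y/y$, so the whole expression is $O(a)$. Thus $\dot{\bar L}_{-1}W=0$, and the varied currents are holomorphic. This proves W1).

\emph{Modes.} We show that $\de W_n=\dot W_n$ for $n>-h_W$. Let $f$ be a smooth function supported in a small disc about $0$ and equal to $1$ near the closure of a smaller disc $D'$. By (\ref{tot}), for $z\in D'$,
\[
\ev{W(z)O(y)\vp(0)X}=f(y)\,\pa_y\frac{\ev{\Psi_W(y)\vp(0)X}}{z-y}+\sum_{n>-h_W}\frac{\ev{O(y)(W_n\vp)(0)X}}{z^{n+h_W}}+F(z,y),
\]
where $F$ is holomorphic in $z\in D'$. We insert this into (\ref{first}). In the last two terms the cutoff at $y=z$ may be omitted, with an error $O(a^2)$. The second term gives $\sum_nz^{-n-h_W}\de\ev{(W_n\vp)(0)X}$. After an integration by parts the first term gives
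\[
\int d^2y\,\big(\pa\chi_a(y)+\pa\chi_a(y-z)-\pa f(y)\big)\,\frac{\ev{\Psi_W(y)\vp(0)X}}{z-y}\,.
\]
The contribution of $\pa f$ is holomorphic in $D'$. That of $\pa\chi_a(y-z)$ is $O(a)$, because its leading term has angular average zero. In that of $\pa\chi_a(y)$ we expand $1/(z-y)$ in powers of $y$. By (\ref{dW2}) its finite part is $\sum_nz^{-n-h_W}\ev{(\dot W_n\vp)(0)X}$. All these expansions are uniform for $z$ on a circle about $0$. The same then holds for the integral of $F$, and by Cauchy's formula its finite part is holomorphic inside the circle. Comparing principal parts at $z=0$ proves the claim.

This gives the first statement of W3). Moreover $\de J_0=0$, since $\Psi_J=0$, and $\de(L_0-\bar L_0)=0$, since $(y\pa-\bar y\pb)\chi=0$.

\emph{The algebra.} By W1), $\ev{\Psi_W(y)W'(0)X}$ is an integer power of $y$ times a function smooth at $0$. Its expansion contains only terms $y^p\bar y^l$ with $l\ge0$. The integral of such a term against $\pa\chi_a$ vanishes unless $p=l+1$, and is then $O(a^{2l+2})$. By (\ref{dW2}), $\de W_n$ annihilates every holomorphic current. This includes $\de L_{-1}$, and W2) follows.

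\emph{Dilatations.} Fix $\cV_\De$ and write $K=K_O^\De$. Apply the contour integrals for $H$ to the product $O(y)\vp(0)$ and compare the expansions (\ref{ope}). This gives $[H,K(y)]=(y\cdot\nabla+2)K(y)$ in the sense of distributions, that is $e^{-\tau H}K(y)e^{\tau H}=e^{-2\tau}K(e^{-\tau}y)$ for $\tau\ge0$. By (\ref{dW}), $\de H=\int(y\cdot\nabla\chi)K\,d^2y$. Duhamel's formula now yields
\begin{align*}
\de(\la^{-H})\,\la^H&=-\int_0^{\log\la}d\tau\,e^{-\tau H}\de H\,e^{\tau H}\\
&=-\int_0^{\log\la}d\tau\int d^2y\ \pa_\tau\chi(e^\tau y)\,K(y)=\int d^2y\,\big(\chi(y)-\chi(\la y)\big)K(y).
\end{align*}
By (\ref{dT}) this equals $\de\cT\,\cT^{-1}$, which completes W3). \qed

\subsection{Summation of the series}

Let $g$ be a linear map of $V_*$ close to the identity, which preserves dimension, spin and R-charges. To a state $\vp\in V_\De$ we assign the field $P_\De g\vp$. In particular this chooses $\one$ and the currents. Given $t\in\cM$, let $O$ be the sum of the fields (\ref{marg}) formed with the modes (\ref{modes}) and the fields $P_1g\Phi^{q,\bar q}_t$. We consider the differential equation
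\begin{equation}\label{ode}
\frac{dk}{ds}=\de k,\qquad\frac{d\si}{ds}=\de\si,\qquad P_\De\frac{dg}{ds}\vp=-D(P_{\De,\eps}\,g\vp),
\end{equation}
with $k=\si=0$ and $g=1$ at $s=0$. The last equation says that the fields move by parallel lifts. The right hand sides are analytic in $(k,\si,g)$ in a full neighbourhood of the initial point, and they are linear in $t$. For small $t$ the solution therefore exists for $|s|\le1$, and it is an analytic function of $st$. Its components $k,\si$ do not depend on $\De_*$.

We claim that for every $n$ the Taylor series of the solution satisfies (\ref{fix}) and W1)--W3) over $A_n=\mathbb C[s]/(s^n)$. For $n=1$ this is the undeformed theory. Suppose it holds for $n$. The substitution $s\mapsto s+\eps$ is an injective homomorphism $A_{n+1}\to A_n[\eps]$, and it commutes with all our constructions. By (\ref{ode}) it maps the data over $A_{n+1}$ to the varied data of Propositions 4 and 5. These satisfy (\ref{fix}) and W1)--W3), so the claim holds for $n+1$.

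By analyticity the value $(k,\si)$ at $s=1$ is a fixed point in the numerical case. We define $\ev X^t_S$ by (\ref{corr}) for the fields $P_\De g\vp_j$, and $W_n(t)$ by (\ref{modes}). They are holomorphic in a ball $\|t\|<t_*$ which depends only on $\De_*$. The correlation functions are locally bounded in the points and have smooth Taylor coefficients, hence they are continuous. The Ward identities, written as integrals over segments and contours, hold for all Taylor coefficients and therefore for the sums. Equation (\ref{first}) over $A_n$ is statement iii).

To pass to the plane we may assume, by (\ref{scal}), that $x_1=0$ and $|x_j|\le\frac12$. Let $\Pi$ be the product of the fields of $X$. We have $\cT\one=\one$ by W1) and W3). So (\ref{exp}) and (\ref{merge}) show that
\[
\ev X^t_\infty=\lim_{a\to0}\ \ev X^t_{S/a}\big/\ev\one^t_S
\]
exists, uniformly in $t$ and locally uniformly in the points. It is the coefficient of $\one$ in $P_0\Pi$. Holomorphy in $z$ and the principal parts of $\ev{W(z)X}$ pass to the limit. For $n<h_W$ consider the integral of $z^{n+h_W-1}\ev{W(z)X}_{S/a}$ over a circle enclosing all $x_j$. We enlarge its radius to $S/(4a)$ and rescale. By Proposition 2 the integral equals
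\[
a^{-n}\sum_{\De\le1}\oint_{|z|=S/4}dz\,z^{n+h_W-1}\ev{W(z)\,(\cT^MP_\De\Pi)(0)}_S+o(1).
\]
The terms with $\De>n$ tend to zero. Those with $\De\le n$ vanish, because $W_n\cV_\De=0$. For $\De<n$ this follows from the grading, for $\De=n=0$ from W1), for $\De=n=\frac12$ from Lemma 1, and for $\De=n=1$ from $2L_1=\{G^+_{1/2},G^-_{1/2}\}$. Thus $\ev{W(z)X}^t_\infty=O(z^{-2h_W})$, and it is the sum of its principal parts. We have proved i), ii) and iii) of Theorem 1. Statement v) is a second order computation, given in Appendix A.

\section{Restoration of reflection positivity}

Let $t$ be real. All our constructions commute with $\theta$, if $\si$ is mapped to $\bar\si$ and $g$ to $\theta g\theta$. By uniqueness in (\ref{ode}), $\theta k=k$, $\si$ is real, and $g$ commutes with $\theta$. Reflection positivity is violated at finite cutoff by the polymers near the mirror ${\rm Im}\,x=0$. We remove them, regard their removal as an insertion along the mirror, and cancel its relevant part.

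For even $b\in\cB$ add to $k$ the interaction $\int_{\mathbb R}b(y)\,dy$, of rank $1$. By Proposition 1 the plane flow preserves this form and replaces $b$ by
\[
\la\cT_0b+\mathcal N(b).
\]
The map $\mathcal N$ commutes with $\theta$, $\mathcal N(0)=0$, and its Lipschitz constant is $O(\|k\|+|\si|+\|b\|)$.

Take the polymers of $k$ which have a centre in the strip $|{\rm Im}\,x|<1$. Root each at the real part of one such centre, chosen uniformly, and change the sign. This defines $b_{\rm cut}=\theta b_{\rm cut}$, with $\|b_{\rm cut}\|\le C\|k\|_{16}\le C\|k\|$. Every other polymer of $k$ lies on one side of the strip, because its steps are shorter than $2$.

Let $P$ be the sum of the Riesz projections of $\cT_0$ with $\De\le1$. For a state $\vp$ in its range, let $\vp^+\in\cB$ be the field $\vp$ at the point $i$, rooted at $0$. Then $P\vp^+$ is the Taylor expansion of $\vp(i)$ up to dimension $1$. So $\vp\mapsto P\vp^+$ is triangular and invertible. For even $\xi=\theta\xi$ in the range of $P$, solve $P\vp^+=\xi/2$ and put $b_\xi=\vp^++\theta\vp^+$. Then $Pb_\xi=\xi$.

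\begin{lemma}
For small real $t$ there is $\xi$ such that the flow starting at $b_0=b_{\rm cut}+b_\xi$ satisfies $\|b_N\|\le C\|k\|\la^{-N/24}$.
\end{lemma}

\pf We integrate the irrelevant part from the cutoff and the relevant part from the other end:
\begin{align*}
b_N&=(\la\cT_0)^N(1-P)b_0+\sum_{l<N}(\la\cT_0)^{N-1-l}(1-P)\mathcal N(b_l)-\sum_{l\ge N}(\la\cT_0)^{N-1-l}P\mathcal N(b_l),\\
\xi&=-Pb_{\rm cut}-\sum_{l\ge0}(\la\cT_0)^{-1-l}P\mathcal N(b_l),
\end{align*}
where $b_0$ in the first term stands for $b_{\rm cut}+b_\xi$. We have $\|(\la\cT_0)^N(1-P)\|\le C\la^{-N/12}$ and $\|(\la\cT_0)^{-N}P\|\le C$. So the right hand side is a contraction on a small ball of even $\theta$-invariant sequences, with the norm $\sup_N\la^{N/24}\|b_N\|$. Its fixed point is the required trajectory. \qed

Now let $F$ be a finite linear combination of products of fields in $0<{\rm Im}\,x<S/2$. On the torus of side $S'=\la^NS$ we add $b_0$ along both mirrors ${\rm Im}\,x=0$ and ${\rm Im}\,x=S'/2$. In the insertions $F_N$ we keep only the polymers with all centres in $1\le{\rm Im}\,x\le S'/2-1$, and we treat $\theta F_N$ symmetrically. By (\ref{uI}) this changes the insertions by $O(e^{-c\la^N})$. After the cancellation against $b_{\rm cut}$, every polymer lies either in this strip or in its mirror image. Polymers on different sides are always compatible, and the two interactions are mirror images of each other. The partition function with these insertions therefore has the form (\ref{rp0}) and is nonnegative.

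Lemma 3 remains valid in the presence of the line interactions. Indeed, all $b_l$ are small, and a polymer which meets both mirrors is large. At side $\la^lS$ the insertions are at distance at least $c\la^l$ from the mirrors. So joining one of them to a line polymer costs a factor $e^{-c\la^l}$, as in (\ref{uI}). After $N-l$ steps our nonnegative number thus equals $Z_{\la^lS}[\theta F_l\cdot F_l]$, computed with $b_{N-l}$ on the mirrors, up to an error $O(e^{-c\la^l})$ which is uniform in $N$. We let $N\to\infty$, using Lemma 5, and then $l\to\infty$. The result is
\[
\ev{\theta F\cdot F}^t_S\ge0 .
\]
In particular $\ev\one^t_S=1+O(\|k\|)$ is positive, and the inequality passes to the plane. This proves iv).

To summarize, the supersymmetric marginal fields of the two Gepner models generate analytic families of fixed points, with 80 and 168 real parameters. Their correlation functions are the sums of the series of conformal perturbation theory, and they are superconformal and reflection positive.

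\subsection*{Appendix A}

We prove Lemma 1. A state of charge $(m,\bar m)/\sqrt3$ has
\[
h\ge\tfrac16|m|^2\ge\tfrac16\Big|\sum m_i\Big|=\tfrac12|q| .
\]
Equality holds exactly if it has no left oscillators and $\pm m$ is the indicator vector of a set of $3|q|$ indices. Suppose that equality holds on both sides. Then the entries of $m-\bar m$ lie in an interval of three consecutive integers. As they are congruent modulo $3$, they are equal, and so $r$ divides $3(q-\bar q)$.

For $q=\bar q=\pm1$ this gives $m=\bar m$, with $\binom r3$ states for each sign. For $q=-\bar q=\pm1$ it requires $r=6$ and complementary sets, with $20$ states for each sign. The totals are $4\cdot20=80$ and $2\cdot84=168$. The states $\Phi$ are recovered from (\ref{marg}) by applying $G^q_{1/2}\bar G^{\bar q}_{1/2}$, which annihilates the other three types. This gives the dimension of $\cM$.

For the R-charges $(2q,\bar q)$ or $(q,2\bar q)$, the number $r$ must divide $3$ if $q=\bar q$, and $9$ if $q=-\bar q$. The first case is impossible. The second requires $r=9$, where there is no $\Phi$ with $q=-\bar q$.

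If $\bar h=0$, then $\bar m=0$ and the $m_i$ are congruent modulo $3$. So either $m=0$ or $|m|^2\ge6$. Equality occurs only for $r=6$ and $m=\pm(1,\dots,1)$, where $q=\pm2$. This proves the remaining statements.

We turn to v). The mode $G^-_{-1/2}$ maps the vertex operator of an indicator vector $m$ to a sum of vertex operators in which one entry $1$ is replaced by $-2$. Hence $t=\sum_\al t_\al V_\al$ with $|\al_L|^2=|\al_R|^2=2$. Let $\mu\le r$. At $t=0$ we have $\bar L_{-1}j^\mu=0$, and $\bar L_1$ vanishes on the states of weights $(1,1)$. Their first order terms are given by (\ref{dW}). The operator product expansion of the lattice theory yields, for real $t$,
\[
K^2_t(y)j^\mu=-\frac1y\sum_\al t_\al\al^\mu V_\al,\qquad
K^1_t(y)V_\al=-\frac{\bar t_\al}{y\bar y^2}\,\al_L\cdot j+\dots,
\]
where the dots stand for terms of other spin. Since $\int d^2y\,\pb\chi/y=-\pi$, we obtain
\[
\bar L_{-1}(t)j^\mu=\pi\sum_\al t_\al\al^\mu V_\al+O(\|t\|^2),\qquad\bar L_1(t)V_\al=\pi\,\bar t_\al\,\al_L\cdot j+O(\|t\|^2).
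\]
On the span of $j^1,\dots,j^r$ the algebra gives $2\bar L_0=\bar L_1\bar L_{-1}$, and $L_0+\bar L_0=1+2\bar L_0$. The trace is therefore $r+\pi^2\sum_\al|t_\al|^2|\al_L|^2+O(\|t\|^3)$, as claimed. A nonconstant real analytic function takes rational values only on a null set. This completes the proof of v).

\subsection*{Appendix B}

We prove Lemma 2. Replace each $e_i$ by the coherent state $\exp(\sum_{n\ge1}\xi_{i,n}\cdot j_{-n}/\sqrt n)\,V_{\al_i}$, with $\xi_{i,n}\in\mathbb C^{2r}$. The basis vectors are the coefficients of the monomials $\prod\xi^l/\sqrt{l!}$. Put
\[
D_i=\al_i+\sum_n\frac{\xi_{i,n}}{\sqrt n\,(n-1)!}\,\pa^n_{x_i},
\]
with $\pb$ for the right moving components, and let $E(x)=S\vartheta_1(x/S)/\vartheta_1'(0)$ be the prime form of the square torus. We use the standard trace formula of the lattice theory, see [MT] for its chiral form. For $\sum\al_i=0$ the correlation function is a constant times a sum over $\beta\in\Gamma$. Up to a phase, the term $\beta$ is $e^{-\pi|\beta|^2}$ times the product over the left moving components of
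\[
\exp\Big(\frac{2\pi i}S\,\beta\sum_iD_ix_i+\sum_{i<j}D_iD_j\log E(x_i-x_j)+\frac12\sum_iD_iD_i'\log\frac{E(x_i-x_i')}{x_i-x_i'}\Big|_{x_i'=x_i}\Big),
\]
and of the antiholomorphic analogue over the right moving ones. The operator product expansion is obtained by expanding in Taylor series those terms which couple $\om$ to the other fields and to the torus. It converges in the stated domain.

Let $D_i^{\mathbb R}$ be $D_i$ with the complex conjugates of the derivative terms added. For holomorphic $F$ we have ${\rm Re}\,D_iF=D_i^{\mathbb R}\,{\rm Re}F$. We take absolute values and complete the square in $\beta$. The shifted Gaussian sums over $\Gamma$ are uniformly bounded. Using neutrality we obtain the bound
\[
C\exp\Big(-\frac12\sum_{i,j}D_i^{\mathbb R}\cdot D_j^{\mathbb R}\,\mathcal G_{ij}\Big),\qquad\mathcal G(x)=-\log|E(x)|+\frac{\pi({\rm Im}\,x)^2}{S^2}\,.
\]
Here $\mathcal G_{ij}=\mathcal G(x-x')$ for $i\ne j$, and $\mathcal G_{ii}=\mathcal G(x-x')+\log|x-x'|$. The function $\mathcal G$ is the Green function of the torus, with Fourier multiplier $2\pi/|p|^2$ for $p\ne0$.

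Let $\mu_i$ be the real measure on $\pa D(x_i,\rho_i)$ which acts on harmonic functions as $D_i^{\mathbb R}$. We may replace $D_i^{\mathbb R}$ by $\mu_i$. Indeed, $\mathcal G_{ij}-\pi(|x-x_i|^2+|x'-x_j|^2)/(2S^2)$ is harmonic in each variable, and the subtracted terms drop out of the double sum by neutrality. By Fourier series on the circle the logarithmic energy of $\mu_i$ is $-|\al_i|^2\log\rho_i+\Xi_i$, where $\Xi_i=\sum_n|\xi_{i,n}|^2\rho_i^{-2n}$. Write $\mathcal G[\mu]=\iint\mathcal G\,d\mu\cdot d\mu$ and $\mu=\sum\mu_i=\mu_\om+\mu'$. The bound becomes
\[
C\,e^{-\mathcal G[\mu]/2}\prod_i\rho_i^{-|\al_i|^2/2}\,e^{\Xi_i/2}.
\]
The part of $\mu'$ on the $i$-th circle has mean zero. By the trace inequality its value on a test function $f$ is at most $C\,\Xi_i^{1/2}\|\nabla f\|_{L^2(D(x_i,\rho_i))}$. The discs are disjoint, so $\mathcal G[\mu']\le C\sum\Xi_i$. Positivity of $\mathcal G$ gives $\mathcal G[\mu]\ge\frac12\mathcal G[\mu_\om]-\mathcal G[\mu']$. Further, $\int_0^\infty dR\,R^{-3}|\hat1_{D(0,R)}(p)|^2$ is a finite multiple of $|p|^{-2}$. So for small $c_0$ the functional $\cE$ is at most $\frac14\mathcal G$ on neutral measures, on the torus and on the plane. We arrive at the bound
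\begin{equation}\label{coh}
C\,e^{-\cE(\om)}\prod_i\rho_i^{-|\al_i|^2/2}\,e^{C\,\Xi_i}.
\end{equation}
We extract the coefficient of $\xi^l/\sqrt{l!}$ by Cauchy's estimate on the circle $|\xi|^2=l\rho_i^{2n}$. Since $l!\le l^l$, this costs a factor of at most $e^{Cl}\rho_i^{-nl}$. As $\De_e=\frac12|\al|^2+\sum nl$, the first bound of Lemma 2 follows.

For (\ref{ope0}) we take on the plane the scalar product of $\om$ with a coherent state of charge $Q=Q(\om)$ and parameters $\bar\xi_{\infty,n}$. Up to a phase it is the product over the components of
\[
\exp\Big(\sum_{i<j}D_iD_j\log(x_i-x_j)+\sum_{n,i}\frac{\xi_{\infty,n}}{\sqrt n}\,D_ix_i^n\Big).
\]
The real part of the last term is the interaction with a measure of mean zero on the circle $|x|=\de$, of energy $\Xi_\infty=\sum_n|\xi_{\infty,n}|^2\de^{2n}$. We add the measure $-Q\,u_\de$, where $u_\de$ is the uniform probability measure on this circle. The argument above, with $\mathcal G=-\log|x|$, then gives the bound
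\[
e^{-\mathcal G[\mu_\om-Qu_\de]/4}\ \de^{|Q|^2/2}\,e^{C\,\Xi_\infty}\prod_i\rho_i^{-|\al_i|^2/2}\,e^{C\,\Xi_i}.
\]
The potential of $u_\de-u_1$ is constant on $D(0,\de)$. No disc of radius $\frac14$ meets both $D(0,\de)$ and the unit circle. Therefore
\[
\mathcal G[\mu_\om-Qu_\de]+|Q|^2\log(1/\de)=\mathcal G[\mu_\om-Qu_1]\ge4\,\cE(\om).
\]
Cauchy's estimate now gives $|\om_e|\le C^{\De_e}\de^{\De_e-|Q|^2/4}\,w(\om)$. Since $|Q|^2\le2\De_e$, this is (\ref{ope0}) for $B$ large enough.

\bigskip
\noindent{\bf References}

\begin{itemize}
\item[{[BFM]}] G. Benfatto, P. Falco, V. Mastropietro, Functional integral construction of the massive Thirring model: verification of axioms and massless limit, Commun. Math. Phys. {\bf 273}, 67--118 (2007).
\item[{[BY]}] D. Brydges, H.-T. Yau, Grad $\phi$ perturbations of massless Gaussian fields, Commun. Math. Phys. {\bf 129}, 351--392 (1990).
\item[{[C]}] J. Cardy, \emph{Scaling and Renormalization in Statistical Physics}, ch. 5, Cambridge University Press 1996.
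\item[{[D]}] L. Dixon, Some world-sheet properties of superstring compactifications, on orbifolds and otherwise, lectures at the ICTP Summer Workshop, Trieste 1987.
\item[{[DGS]}] M.R. Douglas, T.W. Grimm, L. Schlechter, The tameness of quantum field theory, Part II: Structures and CFTs, arXiv:2302.04275.
\item[{[FGK]}] S. Fredenhagen, M.R. Gaberdiel, C.A. Keller, Symmetries of perturbed conformal field theories, arXiv:0707.2511.
\item[{[FGS]}] J.-F. Fortin, B. Grinstein, A. Stergiou, Limit cycles and conformal invariance, JHEP {\bf 01} (2013) 184.
\item[{[G]}] D. Gepner, Exactly solvable string compactifications on manifolds of $SU(N)$ holonomy, Phys. Lett. {\bf B199}, 380--388 (1987).
\item[{[JO]}] I. Jack, H. Osborn, Analogs for the $c$ theorem for four-dimensional renormalizable field theories, Nucl. Phys. {\bf B343}, 647--688 (1990).
\item[{[Ke]}] C.A. Keller, Conformal perturbation theory on K3: the quartic Gepner point, arXiv:2311.12974.
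\item[{[KM]}] Ch. Kopper, V.F. M\"uller, Renormalization of spontaneously broken SU(2) Yang-Mills theory with flow equations, arXiv:0902.2486.
\item[{[KP]}] R. Koteck\'y, D. Preiss, Cluster expansion for abstract polymer models, Commun. Math. Phys. {\bf 103}, 491--498 (1986).
\item[{[Kr]}] I. Kriz, Perturbative deformations of conformal field theories revisited, arXiv:hep-th/0609018.
\item[{[M1]}] Y. Moriwaki, Two-dimensional conformal field theory, full vertex algebra and current-current deformation, arXiv:2007.07327.
\item[{[M2]}] Y. Moriwaki, Cohomology ring of unitary $N=(2,2)$ full vertex algebra and mirror symmetry, arXiv:2504.09919.
\item[{[MT]}] G. Mason, M.P. Tuite, Torus chiral $n$-point functions for free boson and lattice vertex operator algebras, Commun. Math. Phys. {\bf 235}, 47--68 (2003).
\item[{[NS]}] D. Nemeschansky, A. Sen, Conformal invariance of supersymmetric $\sigma$-models on Calabi-Yau manifolds, Phys. Lett. {\bf B178}, 365--369 (1986).
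\item[{[O]}] L. Onsager, Electrostatic interaction of molecules, J. Phys. Chem. {\bf 43}, 189--196 (1939).
\item[{[P]}] J. Polchinski, Renormalization and effective Lagrangians, Nucl. Phys. {\bf B231}, 269--295 (1984).
\item[{[R]}] Z. Ran, Deformations of manifolds with torsion or negative canonical bundle, J. Algebraic Geom. {\bf 1}, 279--291 (1992).
\item[{[RSZ]}] K. Ranganathan, H. Sonoda, B. Zwiebach, Connections on the state-space over conformal field theories, Nucl. Phys. {\bf B414}, 405--460 (1994).
\end{itemize}

\end{document}
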